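\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{pro}{Proposition}[subsection]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{clm}[pro]{Claim}
\newtheorem{cor}[pro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\Diff}{\mathrm{Diff}_0}
\newcommand{\area}{\operatorname{area}}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\Am}{\mathcal A}

\title[Computing common stabilizations]{Computing the Minimal Common Stabilization of Two Heegaard Splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether two Heegaard splittings of a closed, orientable, irreducible, atoroidal 3-manifold are isotopic. The manifold may be Haken, and the splittings may be weakly reducible or stabilized.

As consequences, in such a manifold one can (1) construct the minimal genus common stabilization of any two splittings and (2) list the splittings of any given genus without repetition. The proof combines Bachman's critical surfaces with the min-max area bounds used by Colding, Gabai and Ketover.
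\end{abstract}
\maketitle

\noindent
Keywords: Heegaard Splitting, Stabilization, Critical Surface, Minimal Surface, Algorithm.

\section{Introduction.}

By the Reidemeister--Singer theorem, any two Heegaard splittings of a closed orientable 3-manifold have a common stabilization. Many stabilizations may be needed \cite{htt}, and to find out how many, one must be able to tell stabilized splittings apart. Bachman proposed to approach this through his {\it critical surfaces} \cite{crit}, which are topological counterparts of minimal surfaces of index two. The main theorem of \cite{twonormal} is the following normal form.

\begin{thm}[Bachman]
\label{t:bachman}
Let $H$ and $H'$ be strongly irreducible Heegaard splittings of a triangulated non-Haken 3-manifold. Then their common stabilization of least genus can be made almost normal or 2-normal by an isotopy.
\end{thm}

This was offered as a step toward an algorithm that computes the number of stabilizations required. A normal form, whether this one or its extension to higher index \cite{normalizing}, supplies candidates for the common stabilization. It does not say which candidates are isotopic.

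Several parts of the problem have been solved. Johannson \cite{johannson} proved finiteness and constructibility results for splittings of Haken manifolds. Li \cite{li} constructs, for a closed orientable irreducible atoroidal manifold, a finite list that contains all splittings of a given genus, possibly with repetitions. Johnson \cite{johnson} decides isotopy and computes the smallest common stabilization for manifolds with nonempty boundary that have a partially flat angled ideal triangulation in the sense of Lackenby \cite{lackenby}. For closed hyperbolic manifolds, the strongest result known to us is this one.

\begin{thm}[Colding--Gabai--Ketover \cite{cgk}]
\label{t:cgk}
The irreducible Heegaard splittings of a closed non-Haken hyperbolic 3-manifold can be listed effectively, with each isotopy class appearing once.
\end{thm}

The splittings distinguished by Theorem \ref{t:cgk} are all strongly irreducible. The theorem does not distinguish stabilized splittings, and its authors mention the minimal common stabilization as a possible later application of their methods. We remove both the hypothesis that the splittings are irreducible and the hypothesis that the manifold is non-Haken.

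\medskip
\noindent {\bf Theorem \ref{t:hyp}} {\it There is an algorithm which, given a triangulated closed orientable hyperbolic 3-manifold and two Heegaard splittings $(V,W)$ and $(V',W')$, decides whether some isotopy takes $V$ to $V'$.}
\medskip

Together with the known classification for small Seifert fibered spaces, this gives our main result. It solves the problem posed in \cite{twonormal} for a class that contains all closed orientable non-Haken manifolds, and for arbitrary splittings.

\medskip
\noindent {\bf Theorem \ref{t:main}} {\it There are algorithms which, given a triangulated closed orientable irreducible 3-manifold with no incompressible torus,
\begin{enumerate}
\item decide whether two Heegaard surfaces are isotopic,
\item construct the minimal genus common stabilization of two Heegaard surfaces, and
\item list the Heegaard surfaces of a given genus, with each isotopy class appearing exactly once.
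\end{enumerate}}
\medskip

We do not treat toroidal or reducible manifolds, and we give no bound on running time.

Two ideas are taken from earlier work. The first, due to Bachman \cite{crit, gordon} and used algorithmically by Johnson \cite{johnson}, is that critical surfaces account for all relations among strongly irreducible generalized Heegaard splittings. The second, from \cite{cgk}, is that min-max theory bounds the area of a family of surfaces, and that isotopies of bounded area with no small essential loops are recorded by a finite graph. Iguchi \cite{iguchi} has applied the second idea to mapping class groups of splittings.

The step that joins them is Theorem \ref{t:connect}. A critical surface may have infinitely many weak reducing pairs, and we have no bound on their complexity. We show that they can all be shrunk within a single connected family of surfaces of bounded area, each member of which has either a small weak reducing pair or no small essential loop. The class of the small pair can change only along stretches of the second kind, and the finite graph sees these.

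Section \ref{s:critical} concerns critical surfaces, and Section \ref{s:area} proves Theorem \ref{t:connect}. The finite graph is built in Section \ref{s:cells} and the algorithm in Section \ref{s:ghs}. Neither Theorem \ref{t:bachman} nor Theorem \ref{t:cgk} is used.

\tableofcontents

\subsection{Basic Definitions.}

Until Theorem \ref{t:main}, $M$ is a closed, connected, orientable hyperbolic 3-manifold. We write $\Diff(M)$ for the group of diffeomorphisms isotopic to the identity.

A {\it surface} is closed, embedded and cooriented, and isotopies respect coorientations. The coorientation points from the {\it lower} side to the {\it upper} side. The genus of a disconnected surface is the sum of the genera of its components. A surface is {\it admissible} if the fundamental group of each component has nontrivial image in $\pi_1M$. It is {\it incompressible} if each component is $\pi_1$-injective and none is a sphere. A {\it curve} is a simple closed curve. Diameters are measured in $M$.

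A {\it compression body} $V$ is made from $\partial_+V\times[0,1]$, with $\partial_+V$ connected, by attaching 2-handles to one end and capping some of the resulting spheres. We put $\partial_-V=\partial V\setminus\partial_+V$. Let $Y$ be a compact connected 3-manifold whose boundary components are divided into a {\it bottom} and a {\it top}. A {\it Heegaard surface} of $Y$ cuts it into a lower compression body $V$ and an upper one $W$, where $\partial_-V$ is the bottom and $\partial_-W$ is the top. If $Y\subset M$ and $\partial Y$ is empty or incompressible in $M$, we call $Y$ an {\it essential piece}. A Heegaard surface of an essential piece is admissible, since its fundamental group maps onto $\pi_1Y$.

\subsection{Conventions on algorithms.}

From a triangulation of $M$ one can compute the hyperbolic structure, with algebraic gluing data \cite{manning, kuperberg}. We compute once and for all a rational $\rho>0$ such that the injectivity radius of $M$ exceeds $1000\rho$.

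Surfaces and maps are of class $C^2$. The conditions imposed on families in Section \ref{s:area} are open, so smooth approximation allows us to quote theorems stated for $C^\infty$ families. An object is {\it explicit} if it is semialgebraic, with algebraic coefficients, in the hyperbolic charts. We pass between explicit and piecewise linear objects by triangulating and smoothing, and we use three standard tools.
\begin{enumerate}
\item First order statements about explicit objects are decidable, and explicit sets can be triangulated effectively \cite{bpr}. In particular we can test transversality and compute upper bounds for diameters, Lipschitz constants and areas.
\item Normal surface theory recognizes balls and products, and decides whether a surface has a compressing disk on a given side with boundary in a given subsurface \cite{matveev}. The word problem in $\pi_1M$ is solvable, so admissibility is decidable too.
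\item An isotopy, disk or coordinate chart that is known to exist can be found by exhaustive search.
\end{enumerate}

\section{Critical Surfaces}
\label{s:critical}

\subsection{Definitions.}

Let $P$ be a connected surface in a 3-manifold. An essential curve on $P$ is a {\it lower curve} if it bounds a disk that has interior disjoint from $P$ and leaves $P$ on the lower side. {\it Upper curves} are defined likewise, and both kinds are called {\it compressing curves}. For a Heegaard surface of an essential piece $Y$, an innermost disk argument shows that it does not matter whether the disks are taken in $Y$ or in $M$.

\begin{dfn}
A {\it weak reducing pair} $(a,b)$ consists of the isotopy classes of a lower curve and an upper curve with geometric intersection number zero. We allow $a=b$. Two pairs are {\it linked} if they are joined by a sequence of weak reducing pairs in which consecutive terms have the same first entry or the same second entry.

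The surface $P$ is {\it strongly irreducible} if it has lower and upper curves but no weak reducing pair. It is {\it critical} if it has at least two linkage classes of pairs.
\end{dfn}

The first notion is from \cite{cg}, and the second is the version of criticality in \cite{gordon}. We will use the next two observations several times.

\begin{lem}
\label{l:link}
If a compressing curve $c$ has intersection number zero with all entries of two weak reducing pairs, then the pairs are linked.
\end{lem}

\begin{proof}
If $c$ is upper, use the sequence $(a,b)$, $(a,c)$, $(a',c)$, $(a',b')$. The other case is symmetric.
\end{proof}

\begin{lem}
\label{l:mv}
Let a simply connected space be covered by open sets $L$ and $U$. If two points are joined by a path in $L$ and by a path in $U$, then they are joined by a path in $L\cap U$.
\end{lem}

\begin{proof}
By Mayer--Vietoris, $H_0(L\cap U)\to H_0(L)\oplus H_0(U)$ is injective.
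\end{proof}

\subsection{Compressible boundary.}

The following lemma combines results of Casson and Gordon \cite{cg} and Bachman \cite{crit, index}. We include a proof adapted to our definitions. The disk of isotopies in it is Bachman's.

\begin{lem}
\label{l:boundary}
Let $P$ be a Heegaard surface of $Y$ that has both lower and upper curves in $Y$. If $\partial Y$ has a compressing disk in $Y$, then $P$ has exactly one linkage class of weak reducing pairs in $Y$.
\end{lem}

\begin{proof}
Let $D_1,\dots,D_n$ be compressing disks for $P$, to be specified later. Choose ball neighborhoods $B_i$ of them in the interior of $Y$, disjoint whenever the disks are. Let $\Delta\times[0,1]$ be a product neighborhood of a compressing disk for $\partial Y$, so thin that it contains no $B_i$. Choose isotopies $\gamma_i^t$, $t\in[0,1]$, supported in $B_i$, such that $\gamma_i^1(\partial D_i)$ misses $\Delta\times[0,1]$.

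Let $\phi$ be a diffeomorphism of $Y$ supported in the interior. Call a compressing curve $c\subset P$ {\it visible} at $\phi$ if $\phi(c)$ misses $\Delta\times[0,1]$, or if $\phi(c)$ is a component of a transverse intersection of $\phi(P)$ with some $\Delta\times\{r\}$. An isotopy class that is visible at $\phi$ remains visible near $\phi$.

There is always a visible curve of the second kind. Indeed, if all curves of a transverse intersection with $\Delta\times\{r\}$ were inessential in $\phi(P)$, then $\partial\Delta$ would be null-homotopic in one of the compression bodies. This is impossible, and an essential curve that is innermost on $\Delta\times\{r\}$ is a compressing curve. A curve of the second kind is disjoint from, or equal to, every visible curve.

Let $L$ and $U$ be the open sets of those $\phi$ with a visible lower and a visible upper curve, respectively. Every $\phi$ lies in one of them. At a point of $L\cap U$, a curve of the second kind forms a weak reducing pair with some visible curve, and by Lemma \ref{l:link} all visible pairs are linked. Their class is therefore locally constant on $L\cap U$.

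First take $D_1$ lower and $D_2$ upper. The paths $\gamma_1^t$ and $\gamma_2^t$ together join a point of $L$ to a point of $U$. Hence they meet $L\cap U$, and a weak reducing pair exists.

Now let $(a,b)$ and $(a',b')$ be two pairs. By outermost arc surgery, two compressing disks in a compression body are joined by a sequence of such disks with consecutive terms disjoint. So there are lower disks $D_1,\dots,D_k$ running from $a$ to $a'$, and upper disks $D_{k+1},\dots,D_n$ running from $b'$ to $b$, with $D_i\cap D_{i+1}=\emptyset$ for all $i$ modulo $n$. The $n$ squares $\{\gamma_i^s\gamma_{i+1}^t: 0\le s,t\le1\}$ fit together cyclically into a family parametrized by a disk. The corners $\gamma_n^1\gamma_1^1$ and $\gamma_k^1\gamma_{k+1}^1$ divide its boundary into an arc in $L$ and an arc in $U$. By Lemma \ref{l:mv} these corners are joined in $L\cap U$. The pairs $(a,b)$ and $(a',b')$ are visible at them, and so are linked.
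\end{proof}

\section{Surfaces of Bounded Area}
\label{s:area}

\subsection{The min-max theorem.}

We need the following result from minimal surface theory. For $n=0$ it is due to Meeks, Simon and Yau \cite[Theorem 1]{msy}. For $n\geq1$ it is the Simon--Smith theorem with Ketover's genus bound; see \cite[Theorem 2.1]{cgk} and \cite{ketover}.

\begin{thm}
\label{t:minmax}
Let $\Sigma\subset M$ be a surface of genus $g$, and let $\phi_x\in\Diff(M)$, $x\in[0,1]^n$, be a smooth family. Let $w$ be the infimum of $\max_x\area\psi_x(\Sigma)$ over all smooth families $\psi_x$ in $\Diff(M)$ that agree with $\phi_x$ on $\partial[0,1]^n$. Suppose that $w>0$, and that $w>\area\phi_x(\Sigma)$ for all $x\in\partial[0,1]^n$. Then $w=\sum m_i\area\Gamma_i$, where the $\Gamma_i$ are closed connected embedded minimal surfaces, possibly one-sided, the $m_i$ are positive integers, and
\[\sum_{\Gamma_i\ \mathrm{orientable}}m_i\,g(\Gamma_i)+\frac12\sum_{\Gamma_i\ \mathrm{nonorientable}}m_i\,(g(\Gamma_i)-1)\le g.\]
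Here the genus of a nonorientable surface is its number of cross-caps.
\end{thm}

{\bf Note.} For $n\le1$ we will also apply this to disconnected $\Sigma$. The existence statement makes no connectedness assumption (see \cite[Section 3]{survey}). The genus bound holds for any almost minimizing min-max sequence, including those that come from level sets of a Morse function; see the remarks after Theorem 1.2 of \cite{ketover}.

\begin{cor}
\label{c:simply}
If $\Sigma$ has genus at most $g$ and $A>4\pi g$, then
\[\PP_A(\Sigma)=\{\phi\in\Diff(M):\area\phi(\Sigma)<A\}\]
is nonempty, path connected and simply connected.
\end{cor}

\begin{proof}
A minimal surface $\Gamma$ in $M$ has curvature at most $-1$, so $\area\Gamma\le-2\pi\chi(\Gamma)$. Thus $w\le4\pi g$ whenever Theorem \ref{t:minmax} applies. If the boundary of a family lies in $\PP_A(\Sigma)$, it follows in all cases that $w<A$, so the boundary extends to a family in $\PP_A(\Sigma)$. Apply this with $n=0,1,2$. For $n=2$ an initial family exists because $\Diff(M)$ is contractible \cite{gabai}.
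\end{proof}

\subsection{Small curves.}
\label{s:small}

The next lemma is a variant of the local arguments in \cite[Section 2]{cgk}.

\begin{lem}
\label{l:small}
Let $F$ be a connected admissible surface and let $d\le100\rho$. Suppose we are given between one and four essential loops on $F$, each of diameter less than $d$. Then $F$ has a compressing curve of diameter less than $8d$ that is disjoint from all of them.
\end{lem}

\begin{proof}
Choose a point $x$ on the first loop. The distances from $x$ to the points of any one loop fill an interval of length less than $d$. Hence there is a ball $B$ about $x$, of radius in $(d,4d)$, whose boundary misses all the loops and is transverse to $F$. It contains the first loop.

Suppose all curves of $F\cap\partial B$ bound disks in $F$. The complement of these disks is connected, misses $\partial B$, and carries $\pi_1F$. It cannot lie inside $B$, because $F$ is admissible. It cannot lie outside $B$, because the first loop is essential. So some curve of $F\cap\partial B$ is essential in $F$, and one that is innermost on $\partial B$ among such curves is a compressing curve.
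\end{proof}

\begin{dfn}
A surface $F$ is {\it $\delta$-fat} if the infimum of the diameters of its essential loops exceeds $\delta$. We always assume $0<\delta\le\rho/10$. A weak reducing pair is {\it small} if each entry has a representative of diameter less than $100\rho$.
\end{dfn}

For the rest of this section, $P$ is a connected admissible surface of genus at most $g$ that has both lower and upper curves, and $A>4\pi g$. Define three open subsets of $\PP_A(P)$:
\begin{align*}
L&=\{\phi:\phi(P)\text{ has a lower curve of diameter less than }\rho\},\\
U&=\{\phi:\phi(P)\text{ has an upper curve of diameter less than }\rho\},\\
T&=\{\phi:\phi(P)\text{ is $\delta$-fat}\}.
\end{align*}

\begin{lem}
\label{l:cover}
The sets $L$, $U$ and $T$ cover $\PP_A(P)$. If $\phi\in L\cap U$, then $\phi(P)$ has small pairs, and they are all linked. Their class, pulled back to $P$, is a locally constant function $\omega(\phi)$ on $L\cap U$.
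\end{lem}

\begin{proof}
Lemma \ref{l:small} with $d=\rho/8$ gives the first statement. If $\phi\in L\cap U$, apply that lemma with $d=\rho$ to a lower and an upper curve. The new curve forms a small pair with one of them. Lemma \ref{l:small} with $d=100\rho$ and Lemma \ref{l:link} show that any two small pairs are linked. Finally, a pair that is small at $\phi$ is small near $\phi$.
\end{proof}

\subsection{Pinching necks.}

Fix a ball $B\subset\mathbb R^3$ and a vertical round cylinder $R$ properly embedded in it. Let $R_\infty$ be the pair of disks obtained by compressing $R$ along its horizontal disk. Fix an isotopy $\gamma^r$, $r\in[0,\infty)$, supported in the interior of $B$, which starts at the identity and deforms $R$ into $R_\infty$ with an ever thinner tube attached. Thus the area of $\gamma^r(R)\setminus R_\infty$ and the diameter of the image of the core circle tend to zero. We take this model to be explicit on bounded intervals of $r$, with known rates of convergence.

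A {\it neck} of a surface $F$ is an embedding $e:B\to M$ such that $e^{-1}(F)=R$ and the core of $e(R)$ is essential in $F$. It is lower or upper according to the side of the horizontal disk. Transporting the model by $e$ gives a compressed surface $F_e$ and an isotopy $\gamma_e^r$ of $M$.

\begin{dfn}
A surface $F$ is {\it $(\delta,A)$-tethered} if it is $\delta$-fat and has a lower neck and an upper neck, for each $e$ of which:
\begin{enumerate}
\item $F_e$ and all the surfaces $\gamma_e^r(F)$ have area less than $A$, and
\item for each $r$, either $\gamma_e^r(F)$ is $\delta$-fat, or the image of the core under $\gamma_e^r$ has diameter less than $\rho$.
\end{enumerate}
\end{dfn}

This property is preserved when $\delta$ decreases and $A$ increases.

\begin{lem}
\label{l:tether}
Given an explicit connected surface $F$ with lower and upper curves, one can compute $\delta$ and $A$ for which it is $(\delta,A)$-tethered.
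\end{lem}

\begin{proof}
Find two explicit necks by search. Their Lipschitz constants give $A$, and also an $r_0$ beyond which both cores have diameter less than $\rho$. A Lebesgue number for the open stars of a triangulation of $F$ bounds the diameters of its essential loops from below. Dividing by a bi-Lipschitz constant for the maps $\gamma_e^r$ with $r\le r_0$ gives a lower bound for the surfaces $\gamma_e^r(F)$. Take $\delta$ smaller than this.
\end{proof}

\begin{thm}
\label{t:connect}
For each weak reducing pair $\pi$ of $P$ there is a point $\phi_\pi\in L\cap U$ such that $\omega(\phi_\pi)$ is the class of $\pi$, and such that the following holds. All the points $\phi_\pi$, and all $\phi\in\Diff(M)$ for which $\phi(P)$ is $(\delta,A)$-tethered, lie in a single path component of $T\cup(L\cap U)$.
\end{thm}

\begin{proof}
Let $e$ be a lower neck of $P$. As $r\to\infty$,
\[\area\psi\gamma_e^r(P)\le\area\psi(P_e)+o(1),\]
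uniformly for $\psi$ in a compact subset of $\Diff(M)$. The diameter of the core also tends to zero uniformly. So if $\psi\in\PP_A(P_e)$, then $\psi\gamma_e^r$ lies in one path component of $L$ for all large $r$. By Corollary \ref{c:simply}, any two choices of $\psi$ are joined by a path in $\PP_A(P_e)$. Applying the uniform estimate to this path shows that the component does not depend on $\psi$. Call it $C_e$. In the same way an upper neck $e$ determines a component $C_e$ of $U$.

\begin{clm}
\label{c:disjoint}
If $e$ and $f$ are disjoint necks, then $C_e\cap C_f$ contains a point at which both cores have diameter less than $\rho$.
\end{clm}

\begin{proof}
Let $P_{ef}$ be the result of compressing along both necks. Corollary \ref{c:simply} provides $\psi\in\PP_A(P_{ef})$. For all large $r$ and $s$,
\[\psi\gamma_e^r\gamma_f^s\in\PP_A(P),\qquad \psi\gamma_f^s\in\PP_A(P_e),\qquad \psi\gamma_e^r\in\PP_A(P_f),\]
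and both cores have diameter less than $\rho$ at $\psi\gamma_e^r\gamma_f^s$. The two isotopies commute. Letting $r\to\infty$ with $s$ fixed shows that this point lies in $C_e$. Letting $s\to\infty$ with $r$ fixed shows that it lies in $C_f$.
\end{proof}

Any two lower necks are joined by a sequence of lower necks with consecutive terms disjoint. To see this, take for each a parallel copy of its disk lying just outside the neck, join these two disks by surgery, and choose thin necks around the resulting disks. By Claim \ref{c:disjoint}, all lower necks determine the same component $C_-$ of $L$. Likewise all upper necks determine the same component $C_+$ of $U$.

Given $\pi$, apply Claim \ref{c:disjoint} to disjoint necks whose cores represent $\pi$. This gives $\phi_\pi\in C_-\cap C_+$, at which $\pi$ is small.

Let $\widehat C_-$ be the path component of $L\cup T$ that contains $C_-$, and let $\widehat C_+$ be the path component of $U\cup T$ that contains $C_+$. Suppose $\phi(P)$ is tethered, and pull its two necks back to $P$. For the lower one, the ray $\phi\gamma_e^r$ starts at $\phi$, stays in $L\cup T$, and enters $C_-$. So $\phi\in\widehat C_-$, and similarly $\phi\in\widehat C_+$.

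Thus all the points in the statement lie in $\widehat C_-\cap\widehat C_+$. The open sets $L\cup T$ and $U\cup T$ cover the simply connected space $\PP_A(P)$, and their intersection is $T\cup(L\cap U)$. Lemma \ref{l:mv} completes the proof.
\end{proof}

\section{Cell Decompositions}
\label{s:cells}

We now record fat surfaces of bounded area in a finite graph. The patterns below correspond to the crudely normal surfaces of \cite{cgk}. To convert area into weight along an isotopy, we use two movable cell decompositions and hold one still while the other moves.

\subsection{Walls and patterns.}

Fix rational $\delta$ and $A$. We need explicit functions $z_1,\dots,z_m:M\to\mathbb R$, and a partition $\{1,\dots,m\}=I\sqcup J$, with the following properties.
\begin{enumerate}
\item For each $c\in[0,1]^m$, the {\it walls} $z_i^{-1}(c_i)$ are regular level sets in general position.
\item The union $K(c)$ of all walls is the 2-skeleton of a regular cell decomposition of $M$, whose 1-skeleton is the union of the double curves. The same holds for the unions $K_I(c)$ and $K_J(c)$ of the walls indexed by $I$ and by $J$.
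\item For each 3-cell of these decompositions, the union of its positions over all $c$ has diameter less than $\delta$.
\end{enumerate}
Condition (3) makes sense because, by (1), a change in $c$ is realized by an ambient isotopy.

Such functions exist. Take a fine triangulation of $M$ and cut each tetrahedron into four cubes. The midsquares of the cubes form embedded spheres, one about each vertex of the triangulation, and their union is the 2-skeleton of the decomposition dual to the cubes. Take two parallel copies of each sphere, one for $I$ and one for $J$. Together they give the decomposition dual to the one in which each cube is cut into eight. Smooth the spheres, and let $z_i^{-1}([0,1])$ be a thin collar of the $i$th. The conditions are open and can be checked, so an explicit system can be found by search.

A {\it pattern} $G$ in one of these 2-complexes consists of finitely many points in the interiors of the 1-cells together with, in each 2-cell, disjoint arcs that pair off the points on its boundary. Its {\it weight} is the number of points. There are finitely many combinatorial types of each weight. A pattern meets the boundary of each 3-cell in disjoint curves, and filling these with disjoint disks gives a closed surface $S(G)$. We consider only patterns for which $S(G)$ is two-sided, and we regard a coorientation as part of the pattern. A graph {\it fills} a surface if its complement is a union of open disks.

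\begin{lem}
\label{l:pattern}
Let $F$ be an admissible surface transverse to one of the complexes $K$ above.
\begin{enumerate}
\item If a union $G$ of components of $F\cap K$ fills $F$, then $F$ is isotopic to $S(G)$ by an isotopy fixing $G$.
\item If $F$ is $\delta$-fat, there is exactly one such $G$. We call it the {\it main pattern} of $F$ in $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each component of $G$ carries the fundamental group of a component of $F$. So it is not a circle in a 2-cell, and $G$ is a pattern. Moreover no component of $G$ lies in a ball, so the exterior of $G$ is irreducible. After making $F$ and $S(G)$ agree near $G$, we are left with two systems of disjoint disks in this exterior that have the same boundary. Such systems are isotopic rel boundary.

(2) Let $F_0$ be a component of $F$, and let $Q$ be a regular neighborhood in $F_0$ of $F_0\cap K$. Each component of $F_0\setminus Q$ lies in a 3-cell, so all loops in it are trivial in $F_0$. In particular each curve of $\partial Q$ bounds a disk in $F_0$. Remove the maximal such disks. What remains carries $\pi_1F_0$, and is a component of $Q$ or of its complement. It must be a component of $Q$. The corresponding component of $F_0\cap K$ fills $F_0$, and all the others lie in its complementary disks.
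\end{proof}

\subsection{The finite graph.}

\begin{pro}
\label{p:graph}
One can construct a finite graph $\GG(\delta,A)$ whose vertices are explicit admissible surfaces, with adjacent vertices isotopic. Each admissible $\delta$-fat surface $F$ of area less than $A$ determines a component $\kappa(F)$ of this graph, with the following properties.
\begin{enumerate}
\item $\kappa$ is constant along isotopies through such surfaces.
\item $\kappa(F)$ can be computed when $F$ is explicit.
\item Some $\theta\in\Diff(M)$ takes $F$ to a vertex $S$ of $\kappa(F)$ in such a way that, for all $d$, both $\theta|_F$ and its inverse take essential curves of diameter less than $d$ to curves isotopic to ones of diameter less than $d+\rho$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\lambda$ be a Lipschitz constant for all the $z_i$, and choose an integer $k\ge100m^2\lambda^2A$. The vertices are the admissible surfaces $S(G)$, one for each type of pattern of weight at most $k$ in $K_I(0)$ or $K_J(0)$. For the edges, consider each pattern $G$ of weight at most $k$ in $K(0)$ with $S(G)$ admissible. Whenever $G_I$ and $G_J$ are unions of components of $G\cap K_I(0)$ and $G\cap K_J(0)$, and each of them fills $S(G)$, join $S(G_I)$ to $S(G_J)$. By Lemma \ref{l:pattern} both are isotopic to $S(G)$.

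Let $F$ be as in the statement. Let $\Omega(F)$ be the open set of $c\in[0,1]^m$ for which $F$ is transverse to all strata of $K(c)$ and meets the double curves in at most $k$ points. Transversality holds for almost every $c$ by Sard's theorem. Each map $(z_i,z_j):F\to\mathbb R^2$ has Jacobian at most $\lambda^2$. By the area formula, the mean number of intersections with the double curves is at most $m^2\lambda^2A$. Hence $\Omega(F)$ has measure at least $0.99$.

Write $c=(u,v)\in[0,1]^I\times[0,1]^J$. For $c\in\Omega(F)$, the main patterns of $F$ in $K_I(c)$ and $K_J(c)$ define vertices $S_I(F,u)$ and $S_J(F,v)$. Both patterns fill $F$, so they are contained in the main pattern $G$ of $F$ in $K(c)$. By Lemma \ref{l:pattern} they fill $S(G)$. The two vertices are therefore adjacent.

Call $u$ {\it typical} for $F$ if $\{v:(u,v)\in\Omega(F)\}$ has measure greater than $1/2$. The typical $u$ form an open set of measure at least $0.98$. If $u$ and $u'$ are typical, some $v$ works for both, so $S_I(F,u)$ and $S_I(F,u')$ have the common neighbor $S_J(F,v)$. Define $\kappa(F)$ to be the component that contains $S_I(F,u)$ for all typical $u$.

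(1) Choose a compact set $\Omega_0\subset\Omega(F)$ of measure greater than $0.9$. If $F'$ is close enough to $F$, then $F$ and $F'$ have main patterns of the same type for all $c\in\Omega_0$. Some $(u,v)\in\Omega_0$ has $u$ typical for both surfaces. So $\kappa(F')=\kappa(F)$.

(2) Search for a rational $u$ and a finite union $Z$ of closed rational boxes, of measure greater than $1/2$, with $\{u\}\times Z\subset\Omega(F)$. This is a first order condition, and the search ends because $\Omega(F)$ is open. Then read off the main pattern for this $u$.

(3) Take $c=(u,v)\in\Omega(F)$ with $u$ typical. Let $G$ be the main pattern in $K_I(c)$, and put $S=S_I(F,u)$. Carry $K_I(c)$ to $K_I(0)$ cell by cell, and follow this by the isotopy of Lemma \ref{l:pattern}. The resulting $\theta$ takes $F$ to $S$ and moves each point of $G$ less than $\delta$.

The frontier of each disk of $F\setminus G$ lies in the boundary of one 3-cell, so it has diameter less than $\delta$. An essential curve that meets such a disk also meets its frontier. By pushing radially in these disks, we can isotope an essential curve of diameter less than $d$ into an arbitrarily small neighborhood of a subset of $G$ of diameter less than $d+2\delta$. Its image under $\theta$ then has diameter less than $d+5\delta<d+\rho$. The same argument applies with $F$ and $S$ exchanged.
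\end{proof}

\subsection{Marked vertices.}

Choose finitely many points so that every point of $M$ is within $\rho$ of one of them. Given a connected vertex $S$, take a ball about each of these points, with radius in $(3\rho,4\rho)$ and boundary transverse to $S$. Call $S$ {\it marked} if one of the balls contains a lower curve of $S$ and one of the balls contains an upper curve. This is decidable. By Lemma \ref{l:small} with $d=8\rho$, a marked vertex has a weak reducing pair represented by curves of diameter less than $64\rho$. Find one such pair and call it $\pi_S$.

\begin{lem}
\label{l:marked}
In the notation of Section \ref{s:small}, let $\phi\in T\cap L\cap U$. Then $\kappa(\phi(P))$ contains a marked vertex $S$ such that some element of $\Diff(M)$ takes $P$ to $S$ and takes a pair in the class $\omega(\phi)$ to $\pi_S$.
\end{lem}

\begin{proof}
Apply Proposition \ref{p:graph}(3) to $\phi(P)$. The vertex $S$ has lower and upper curves of diameter less than $2\rho$, so it is marked. The pair $\theta^{-1}(\pi_S)$ has representatives of diameter less than $65\rho$, so it is small. Hence $\theta\phi$ is the required map.
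\end{proof}

Part (1) of the next theorem is well known (compare \cite{jo, large}). Parts (2) and (3) extend the tests of \cite{cgk} from Heegaard surfaces of non-Haken manifolds to the surfaces we need.

\begin{thm}
\label{t:decide}
The following hold for explicit surfaces in $M$.
\begin{enumerate}
\item Isotopy of incompressible surfaces is decidable. One can construct a finite list that contains, up to isotopy, all of those of genus at most $g$.
\item One can decide whether a connected admissible surface is strongly irreducible.
\item Isotopy of strongly irreducible admissible surfaces is decidable. Each one of genus at most $g$ is isotopic to a vertex of $\GG(\rho/10,13g)$.
\end{enumerate}
\end{thm}

\begin{proof}
In each part, let $g$ bound the genera involved and take $A>4\pi g$.

(1) Every incompressible surface is $\rho/10$-fat. If $A$ exceeds the areas of $N$ and $N'$, then Corollary \ref{c:simply} and Proposition \ref{p:graph} show that $N$ and $N'$ are isotopic exactly when $\kappa(N)=\kappa(N')$. Since $13>4\pi$, they also show that the incompressible vertices of $\GG(\rho/10,13g)$ form the required list.

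(2) First test whether the surface $P$ has lower and upper curves. If it does, choose $\delta$ and $A$ so that $P$ is tethered. We claim that $P$ has a weak reducing pair exactly when $\kappa(P)$ contains a marked vertex. A marked vertex of $\kappa(P)$ has a weak reducing pair and is isotopic to $P$, which gives one direction. Conversely, if $P$ has a pair $\pi$, Theorem \ref{t:connect} gives a path in $T\cup(L\cap U)$ from the identity to $\phi_\pi$. Both sets are open, so the component of $T$ that contains the identity meets $L\cap U$. Now apply Lemma \ref{l:marked} and Proposition \ref{p:graph}(1).

(3) Choose $\delta$ and $A$ so that both surfaces $P$ and $P'$ are tethered. Since $P$ is strongly irreducible, $L\cap U=\emptyset$. If $P'=\phi(P)$ with $\phi\in\Diff(M)$, Theorem \ref{t:connect} joins the identity to $\phi$ in $T$. Thus $P$ and $P'$ are isotopic exactly when $\kappa(P)=\kappa(P')$.

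For the last statement take $\delta=\rho/10$ and $A=13g$. The open sets $L$ and $U$ are disjoint, and they are nonempty by the proof of Theorem \ref{t:connect}. They cannot cover the connected space $\PP_A(P)$, so $T\ne\emptyset$.
\end{proof}

\section{The classification of Heegaard splittings.}
\label{s:ghs}

\subsection{Generalized Heegaard splittings.}

The material of this subsection and the next is modeled on \cite{thin, gordon}. We allow spheres and products at intermediate stages, which shortens the case analysis.

\begin{dfn}
A {\it generalized Heegaard splitting} (GHS) $X$ of $M$ consists of a possibly empty surface $N$, together with a Heegaard surface for each component of $M$ cut along $N$. These components are the {\it pieces}, the components of $N$ are the {\it thin levels}, and the Heegaard surfaces are the {\it thick levels}. The bottom of a piece consists of the thin levels whose coorientations point into it. We require that the pieces can be ordered so that each thin level points from an earlier piece to a later one.
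\end{dfn}

We consider GHSs up to isotopy, and use three operations.
\begin{enumerate}
\item {\it Ball deletion.} Remove a thin sphere and all levels inside the ball it bounds.
\item {\it Consolidation.} Remove a thick level and a thin level, of positive genus, that cobound a product compression body.
\item {\it Splitting.} Let $\mathbf D$ and $\mathbf E$ be collections of properly embedded disks in the lower and upper compression bodies of a thick level $P$, all disjoint and with boundaries on $P$. They may be empty, and their boundaries may be inessential. Write $P/\mathbf D$ for the result of surgery along $\mathbf D$. Replace $P$ by the thick surface $P/\mathbf D$, the thin surface $P/(\mathbf D\cup\mathbf E)$ and the thick surface $P/\mathbf E$, pushed apart in this order.
\end{enumerate}
Each operation produces a GHS. For consolidation, the ordering condition survives because the deleted thin level was the entire bottom, or the entire top, of a piece.

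A GHS is {\it reduced} if neither (1) nor (2) applies. It then has no thick spheres either, since $M\neq S^3$. So every thick level of a reduced GHS has lower and upper curves in its piece.

\begin{lem}
\label{l:reduce}
Every maximal sequence of ball deletions and consolidations takes $X$ to the same reduced GHS $\overline X$. Removing a thick sphere and a thin sphere that cobound a product compression body does not change $\overline X$.
\end{lem}

\begin{proof}
Both operations lower the number of levels. By induction on this number, it suffices to show that any two first steps can be continued to a common result.

The balls bounded by disjoint spheres are nested or disjoint, which settles the case of two ball deletions. The levels removed by a consolidation lie both inside or both outside the ball of a given thin sphere. In the first case the ball deletion absorbs the consolidation, and in the second the two commute. Two consolidations commute unless they share a level, and then they give isotopic results.

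For the second statement, let $S_0$ be the thin sphere. Let $S_1,\dots,S_k$ be the thin levels of the other compression body of the thick sphere. The $S_i$ together bound a punctured ball $B$. Since $M\ne S^3$, one of them bounds a ball containing $B$. If it is $S_i$ with $i>0$, deleting that ball gives the same result before and after the removal. If it is $S_0$, deleting its ball before the removal has the same effect as deleting the balls of $S_1,\dots,S_k$ afterward.
\end{proof}

\begin{dfn}
Let $X$ be reduced, and let $\pi$ be a weak reducing pair of a thick level in its piece. Split along disjoint disks representing $\pi$, and then reduce. Any GHS $X_\pi$ obtained in this way is a {\it weak reduction} of $X$.

We call $X$ {\it strongly irreducible} if every thick level is strongly irreducible in its piece. We call $X$ {\it critical} if one thick level is critical in its piece and the rest are strongly irreducible. An {\it outcome} of $X$ is a strongly irreducible GHS obtained from $X$ by zero or more weak reductions.
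\end{dfn}

The {\it complexity} of a GHS is the list of genera of its thick levels, in nonincreasing order, compared lexicographically. Weak reduction lowers it, so outcomes exist.

A GHS gives a handle decomposition of $M$, with 0- and 1-handles in the lower compression bodies and 2- and 3-handles in the upper ones. Attaching all 0- and 1-handles first gives a Heegaard splitting $\Am(X)$, the {\it amalgamation} \cite{amalgam}. It is well defined up to isotopy \cite[Proposition 3.1]{lackenby}. Its genus is called the {\it genus} of $X$.

Splitting and consolidation do not change $\Am(X)$, because they only reorder handles and create or cancel pairs of indices $0,1$ or $2,3$. Ball deletion removes from $\Am(X)$ a connected summand that is a splitting of $S^3$, and this summand is standard by Waldhausen's theorem \cite{sphere}. Therefore
\begin{equation}
\label{e:stab}
\Am(X)\text{ is obtained from }\Am(X_\pi)\text{ by zero or more stabilizations.}
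\end{equation}

\begin{lem}
\label{l:bounds}
Let $X$ be a strongly irreducible or critical GHS of genus at most $g$. Then its thin surface $N$ is empty or incompressible, $N$ has genus at most $g^2$, and each thick level has genus at most $g$.
\end{lem}

\begin{proof}
By Lemma \ref{l:boundary}, no thin level compresses in an adjacent piece. An innermost disk argument shows that none compresses in $M$. As $M$ is hyperbolic, all levels then have genus at least two.

For a compression body put $e(V)=(\chi(\partial_-V)-\chi(\partial_+V))/2$. Let $V_i$ and $W_i$ be the compression bodies of the $i$th piece. None is a product, a ball or a solid torus, so each has $e\ge1$. Counting handles gives $\sum e(V_i)\le g-1$, so there are fewer than $g$ pieces.

The $j$th thick level, together with the thin levels that run from earlier pieces to later ones, is a surface with
\[-\chi/2=\sum_{i\le j}e(V_i)-\sum_{i<j}e(W_i)\le g-1.\]
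So that thick level has genus at most $g$, and hence so does the bottom of its piece. Every thin level lies in the bottom of some piece.
\end{proof}

\subsection{Comparing weak reductions.}

\begin{lem}
\label{l:split}
Let $Z'$ be obtained from a GHS $Z$ by splitting a thick level $P$ along at most one lower disk $D$ and at most one upper disk $E$. Then $\overline{Z'}$ is either $\overline Z$ or a weak reduction of $\overline Z$.
\end{lem}

\begin{proof}
Perform the ball deletions of $Z$ in both $Z$ and $Z'$. If $P$ is deleted, the two become equal. So we may assume that $Z$ has no spheres.

Suppose both disks are present and have essential boundary. Then no consolidation removes $P$, and every consolidation of $Z$ can also be performed in $Z'$. Doing so turns $Z'$ into a splitting of $\overline Z$ along a weak reducing pair, as required.

Otherwise, by symmetry, $D$ is absent or $\partial D$ bounds a disk $D_0\subset P$. If $D$ is absent, the new levels are $P$ and two parallel copies of $P/E$. A sphere of $P/E$ bounds a ball in the upper compression body. Deleting such balls and consolidating the remaining parallel pairs returns us to $Z$.

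If $D$ is present, it is parallel to $D_0$. If $E$ is absent or $\partial E$ lies outside $D_0$, deleting the ball between $D$ and $D_0$ reduces to the previous case. If $\partial E\subset D_0$, then $E$ is also parallel into $D_0$. The new spheres then bound balls near $D_0$ that contain no level of positive genus. Deleting them leaves three parallel copies of $P$, and one consolidation returns us to $Z$.
\end{proof}

\begin{lem}
\label{l:diamond}
Let $X$ be reduced. Let $\pi$ and $\pi'$ be weak reducing pairs that either lie on different thick levels or are linked. Then $X_\pi$ and $X_{\pi'}$ are joined by a finite sequence of GHSs, each obtained from $X$ by one or more weak reductions, in which consecutive terms are equal or differ by a weak reduction.
\end{lem}

\begin{proof}
If the pairs lie on different levels, split along both and reduce. By Lemma \ref{l:split}, the result is obtained from each of $X_\pi$ and $X_{\pi'}$ by at most one weak reduction.

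For linked pairs it suffices, by symmetry, to treat pairs with the same lower curve. The lower compression body is irreducible, so after an isotopy they are represented by disks $(D,E)$ and $(D,E')$ on a thick level $P$. Outermost arc surgery joins $E$ to $E'$ through compressing disks that miss $D$, with consecutive disks disjoint. So we may assume $E\cap E'=\emptyset$.

Let $Z$ be the splitting of $X$ along $D$ and $\{E,E'\}$. We can also reach $Z$ as follows. First split along $(D,E)$. The disk $D$ extends to a lower disk for the thick surface $P/E$, and $E'$ is an upper disk for that surface. Split each component of $P/E$ along whichever of these two disks are attached to it. The surfaces replacing $P$ are now
\[P/D,\qquad P/(D\cup E),\qquad P/(D\cup E),\qquad P/(D\cup E\cup E'),\qquad P/(E\cup E').\]
The second and third cobound products, and removing them gives $Z$. By Lemmas \ref{l:reduce} and \ref{l:split}, $\overline Z$ is obtained from $X_\pi$ by zero or more weak reductions. By symmetry the same holds for $X_{\pi'}$.
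\end{proof}

\subsection{Isotopies of a single piece.}

Section \ref{s:cells} deals with isotopies in $M$, during which a thick level may pass through the other levels. We now show that this does no harm. We use three known results.
\begin{enumerate}
\item[(a)] (Bonahon \cite[Theorem 2.1]{bonahon}.) In a compact irreducible 3-manifold, the union of compression bodies obtained by compressing the boundary maximally and capping all spheres is unique up to isotopy.
\item[(b)] (Waldhausen \cite[Theorem 7.1]{large}.) In a Haken manifold with incompressible boundary, an orientation preserving homeomorphism that is homotopic to the identity is isotopic to the identity.
\item[(c)] (Scharlemann--Thompson \cite{product}.) A Heegaard surface of $(\text{closed surface})\times[0,1]$ is determined up to isotopy by its genus and the partition of the boundary. Hence each partition admits at most one strongly irreducible Heegaard surface.
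\end{enumerate}

\begin{lem}
\label{l:rigid}
Let $\theta\in\Diff(M)$.
\begin{enumerate}
\item If $\theta$ preserves an incompressible surface $N$, then it preserves each component of $M$ cut along $N$ that is not a product, and is isotopic to the identity on it.
\item If $\theta$ preserves an essential piece $Y$, then it preserves each component of $\partial Y$. Moreover $\theta|_Y$ is isotopic to the identity, unless $Y$ and its complement are both products.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Some lift $\tilde\theta$ to the universal cover commutes with the deck group. It acts on the tree dual to the lifts of $N$. Let $v$ be a vertex lying over a component $Y$. Its stabilizer $\pi_1Y$ also fixes $\tilde\theta(v)$. If $\tilde\theta(v)\ne v$, then $\pi_1Y$ fixes an edge at $v$. In that case a boundary component carries all of $\pi_1Y$, so $Y$ is a product \cite[Theorem 10.2]{hempel}. If $\tilde\theta(v)=v$, then $\theta$ preserves $Y$ and induces an inner automorphism of $\pi_1Y$. Since $Y$ is aspherical, (b) applies.

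(2) Apply (1) to $\partial Y$. This settles the case where $Y$ is not a product. Suppose $Y$ is a product and some complementary component is not. Then $\theta$ is isotopic to the identity on one end of $Y$, so (b) applies to $Y$. In the remaining case $Y$ is a neighborhood of a fiber of a fibration over the circle. Exchanging its ends would reverse the nonzero homology class of the fiber, which $\theta$ cannot do.
\end{proof}

\begin{lem}
\label{l:piece}
Let $P$ and $P'$ be Heegaard surfaces of an essential piece $Y$, and let $\theta\in\Diff(M)$ take $P$ to $P'$.
\begin{enumerate}
\item If $P$ is strongly irreducible, then $P$ and $P'$ are isotopic in $Y$.
\item Suppose $Y$ is a piece of a GHS whose thin levels are incompressible and whose thick levels outside $Y$ are strongly irreducible. Then $\theta|_P$ extends to an element of $\Diff(M)$ that preserves all thin levels and all thick levels outside $Y$.
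\end{enumerate}
\end{lem}

\begin{proof}
Apply (a) to $M$ cut along $P'$, which is irreducible because $P'$ is admissible. After changing $\theta$ away from $P$, we have $\theta(Y)=Y$. If $\theta|_Y$ is isotopic to the identity, then $\theta|_P$ extends to the end of an isotopy supported in the interior of $Y$, and both statements follow.

Otherwise $Y$ and its complement are products, by Lemma \ref{l:rigid}. Then (1) follows from (c). For (2), give the complement a product structure in which the thin levels are horizontal. Since $\theta$ preserves each end, it can be isotoped away from $P$ to be level preserving there \cite[Section 3]{large}. It then preserves each piece. By (c), it can be adjusted in each piece other than $Y$ to preserve the thick level.
\end{proof}

\begin{lem}
\label{l:algorithms}
There are algorithms that do the following.
\begin{enumerate}
\item Decide whether a connected admissible surface $S$ is isotopic to a Heegaard surface of a given essential piece $Y$, and if so find an isotopy.
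\item Construct an outcome $\tau(X)$ of a given reduced GHS $X$.
\item Decide whether two strongly irreducible GHSs are isotopic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Compress the boundary of $M$ cut along $S$ maximally, and cap the spheres. This gives a submanifold $Y_S$ with Heegaard surface $S$. By (a), we must decide whether some isotopy takes $Y_S$ to $Y$ and bottom to bottom. Test whether $\partial Y_S$ is empty or incompressible, and whether it is isotopic to $\partial Y$ when both are cooriented outward (Theorem \ref{t:decide}(1)). If so, find an isotopy; it takes $Y_S$ to $Y$. By Lemma \ref{l:rigid}(2), the resulting matching of boundary components does not depend on the isotopy. Check whether it takes bottom to bottom.

(2) If a thin level is compressible, $X$ is not strongly irreducible, by Lemma \ref{l:bounds}. Otherwise Theorem \ref{t:decide}(2) decides whether it is. If it is not, search for a weak reducing pair, perform the weak reduction, and repeat.

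(3) Decide whether the thin surfaces are isotopic, and if they are, make them equal. We claim that the GHSs are then isotopic exactly when, in each piece, the two thick levels are isotopic in $M$. This condition is decidable by Theorem \ref{t:decide}(3), and it is sufficient by Lemma \ref{l:piece}(1). It is necessary in pieces that are not products by Lemma \ref{l:rigid}(1), and it always holds in products by (c).
\end{proof}

\subsection{A finite set of relations.}

For a GHS $X$ of genus at most $g$, let $\Am_g(X)$ be the result of stabilizing $\Am(X)$ until it has genus $g$.

\begin{thm}
\label{t:relations}
Given $M$ and $g\geq2$, one can construct a finite set of pairs of strongly irreducible GHSs of genus at most $g$ with the following properties. Let $\equiv$ be the equivalence relation that these pairs generate on isotopy classes of such GHSs.
\begin{enumerate}
\item If $X\equiv X'$, then $\Am_g(X)$ and $\Am_g(X')$ are isotopic.
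\item Any two outcomes of a reduced GHS of genus at most $g$ are equivalent under $\equiv$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\delta=\rho/10$, $A=13g$ and $\GG=\GG(\delta,A)$. By Theorem \ref{t:decide}(1) we can list the incompressible surfaces $N$ of genus at most $g^2$. Keep those that satisfy the ordering condition for a GHS, and add the empty surface.

For each piece $Y$ of each $N$, use Lemma \ref{l:algorithms}(1) to find the connected vertices $S$ of $\GG$ that are isotopic to Heegaard surfaces of $Y$. Say that these vertices {\it fit} $Y$. For each one, fix an isotopy into $Y$, and use it to regard $S$ as a Heegaard surface of $Y$. If $S$ is marked, carry $\pi_S$ along.

Now run through all choices of the following data:
\begin{itemize}
\item a listed surface $N$ and one of its pieces $Y$;
\item for every other piece, a strongly irreducible vertex that fits it;
\item two marked vertices $S$ and $S'$ that fit $Y$ and lie in the same component of $\GG$.
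\end{itemize}
Each choice gives two reduced GHSs $X^S$ and $X^{S'}$ that differ only in $Y$. If their genus is at most $g$, record the relation
\begin{equation}
\label{e:relation}
\tau\big((X^S)_{\pi_S}\big)\equiv\tau\big((X^{S'})_{\pi_{S'}}\big).
\end{equation}
There are finitely many relations, and they are computable.

The surfaces $S$ and $S'$ are isotopic in $M$, so $X^S$ and $X^{S'}$ are isotopic by Lemma \ref{l:piece}(2). Together with \eqref{e:stab}, this proves (1).

We prove (2) by induction on the complexity of the reduced GHS $X$. There is nothing to prove if $X$ is strongly irreducible. Otherwise every outcome of $X$ is an outcome of some $X_\pi$. By induction, all outcomes of $X_\pi$ lie in one $\equiv$-class $\nu(\pi)$. We must show that $\nu$ is constant.

By Lemma \ref{l:diamond} and induction, $\nu(\pi)=\nu(\pi')$ when the pairs are linked or lie on different thick levels. In particular $\nu(\pi)$ does not depend on the disks chosen to represent $\pi$. So $\nu$ is constant if two thick levels have weak reducing pairs, or if all pairs are linked.

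It remains to treat the case where $X$ is critical. Let $P$ be its critical level and $Y$ the piece containing $P$. By Lemma \ref{l:bounds} we may assume that the thin surface is on our list. By Theorem \ref{t:decide}(3) and Lemma \ref{l:piece}(1), we may assume that each of the other thick levels is a vertex of $\GG$ in its fixed position. The genus of $P$ is at most $g$, so Section \ref{s:area} applies to $P$. Since $\nu$ depends only on linkage classes, $\nu\circ\omega$ is a locally constant function on $L\cap U$.

\begin{clm}
\label{c:cross}
If $\phi,\phi'\in T\cap L\cap U$ lie in the same path component of $T$, then $\nu(\omega(\phi))=\nu(\omega(\phi'))$.
\end{clm}

\begin{proof}
Let $S$ and $S'$ be the marked vertices that Lemma \ref{l:marked} provides for $\phi$ and $\phi'$. They fit $Y$, and by Proposition \ref{p:graph}(1) they lie in the same component of $\GG$. Form $X^S$ and $X^{S'}$ using the other levels of $X$. By Lemmas \ref{l:marked} and \ref{l:piece}(2), some isotopy takes $X$ to $X^S$ and takes a pair in the class $\omega(\phi)$ to $\pi_S$. Hence $\nu(\omega(\phi))$ is the class of the left side of \eqref{e:relation}. In the same way $\nu(\omega(\phi'))$ is the class of the right side.
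\end{proof}

By Claim \ref{c:cross}, $\nu\circ\omega$ extends to a locally constant function on the union of $L\cap U$ and the components of $T$ that meet it. This union is open and closed in $T\cup(L\cap U)$. By Theorem \ref{t:connect}, the function takes the same value at all the points $\phi_\pi$. Its value at $\phi_\pi$ is $\nu(\pi)$, so $\nu$ is constant.
\end{proof}

\subsection{The main theorems.}

\begin{thm}
\label{t:hyp}
There is an algorithm which, given a triangulated closed orientable hyperbolic 3-manifold and two Heegaard splittings $(V,W)$ and $(V',W')$, decides whether some isotopy takes $V$ to $V'$.
\end{thm}

\begin{proof}
We may assume that the splittings have the same genus $g$, which is at least two. Regard them as reduced GHSs $H$ and $H'$ with no thin levels. Construct the relations of Theorem \ref{t:relations} and the outcomes $\tau(H)$ and $\tau(H')$. There are finitely many relations, so Lemma \ref{l:algorithms}(3) lets us decide whether $\tau(H)\equiv\tau(H')$.

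If $H$ and $H'$ are isotopic, then $\tau(H)$ and $\tau(H')$ are outcomes of the same GHS, and they are equivalent by Theorem \ref{t:relations}(2). Conversely, \eqref{e:stab} gives $H=\Am_g(\tau(H))$ and $H'=\Am_g(\tau(H'))$. So if the outcomes are equivalent, $H$ and $H'$ are isotopic by Theorem \ref{t:relations}(1).
\end{proof}

In the final theorem Heegaard surfaces are not cooriented. For hyperbolic manifolds, the proof gives the cooriented versions of all three statements as well.

\begin{thm}
\label{t:main}
There are algorithms which, given a triangulated closed orientable irreducible 3-manifold with no incompressible torus,
\begin{enumerate}
\item decide whether two Heegaard surfaces are isotopic,
\item construct the minimal genus common stabilization of two Heegaard surfaces, and
\item list the Heegaard surfaces of a given genus, with each isotopy class appearing exactly once.
\end{enumerate}
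\end{thm}

\begin{proof}
Statement (2) follows from (1). Stabilize both surfaces to genus $g$, for successive values of $g$, and test for isotopy. The Reidemeister--Singer theorem guarantees that this stops.

By geometrization, the manifold $M$ is hyperbolic or is Seifert fibered over $S^2$ with at most three exceptional fibers. Searching for both structures at once determines which, and in the second case finds the Seifert invariants (see \cite{kuperberg}).

\medskip
\noindent {\bf Case 1.} {\it $M$ is hyperbolic.} For (1), apply Theorem \ref{t:hyp} with both coorientations of the second surface. For (3), note that by \eqref{e:stab} every splitting of genus $g$ is $\Am_g(X)$ for some strongly irreducible GHS $X$ of genus at most $g$. As in the proof of Theorem \ref{t:relations}, every such $X$ is obtained from a listed thin surface by choosing, for each piece, a strongly irreducible vertex that fits it. This gives a complete finite list, and (1) removes the repetitions.

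\medskip
\noindent {\bf Case 2.} {\it $M$ is Seifert fibered.} Here (3) follows from published classifications. The 3-sphere and the lens spaces have one Heegaard surface of each possible genus \cite{sphere, lens}.

Suppose there are three exceptional fibers. Then the Heegaard genus is two, and the splittings of genus two are classified up to isotopy, in terms of the Seifert invariants, in \cite{bcz}. Let $g\ge3$. By Schultens \cite{seifertstab}, two irreducible splittings have a common stabilization whose genus exceeds the larger of their genera by at most one. Hence all stabilized splittings of genus $g$ are isotopic. By Moriah and Schultens \cite{ms}, an unstabilized splitting is vertical or horizontal, and the vertical ones have genus two. Sedgwick \cite{sedgwick} shows that there is at most one irreducible horizontal splitting, and determines from the Seifert invariants when it occurs. So the list in genus $g$ consists of one stabilized surface, together with this horizontal surface if it exists and has genus $g$.

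For (1), search for an isotopy from each given surface to a member of the list, and compare the two members found.
\end{proof}

\end{document}
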